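\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb C}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Bott}{\mathrm{Bott}}

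\begin{document}

\title{\bf Non-triviality of the Hopf cyclic\\ transverse characteristic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Moscovici and Rangipour showed that the canonical map from the Gelfand-Fuks complex to the Bott complex is a quasi-isomorphism to a Hopf cyclic subcomplex. We prove that, for the general holomorphic pseudogroup in any dimension $n$, the inclusion of this subcomplex is injective in cohomology. Thus all the complex-linear Gelfand-Fuks classes, variable and rigid, are linearly independent as characteristic classes of holomorphic foliations. A single algebraic foliation detects them all. Its characteristic homomorphism has a multiplicative left inverse up to homotopy, in the absolute case and in every reductive relative case. For the real pseudogroup we prove that the Pontryagin classes are independent in all degrees up to $8n/5$; the range previously known was $n+2$.
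\end{abstract}

\section*{Introduction}

Connes and Moscovici \cite{CM} attached a Hopf algebra $\Hc_n$ to transverse geometry in codimension $n$, and proved that its periodic Hopf cyclic cohomology is the Gelfand-Fuks cohomology of the Lie algebra $\Fa_n$ of formal vector fields. Moscovici and Rangipour \cite{MR} located this isomorphism inside equivariant cohomology. By their main theorem, the canonical map from the Gelfand-Fuks complex to the Bott complex factors as
\[
C^\bullet(\Fa_n)\xrightarrow{\ \Ec\ }C^\bullet_{\Hc}\xrightarrow{\ \Theta\ }C^\bullet_{\Bott},
\]
where $C^\bullet_\Hc$ is a Hopf cyclic complex, $\Ec$ is a quasi-isomorphism and $\Theta$ is an inclusion. Rangipour and S\"utl\"u \cite{RS} extended the van Est isomorphism to other bicrossed products and coefficients, and Moscovici \cite{Mos} wrote down cocycles for a Vey basis. These results concern the first arrow. They leave open whether a non-zero Hopf cyclic class stays non-zero in the Bott complex.

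This is the classical problem of the independence of the characteristic classes of foliations \cite{BH}. For real foliations, non-triviality results were announced by Fuks \cite{Fu77}, but the problem is recorded as open in \cite{Hu09}. The complex $C^\bullet_\Hc$ is defined by polynomial formulas in jets, so it serves equally well for holomorphic foliations. There the classes of the lowest degree $2n+1$ were treated by Baum and Bott \cite{BB}. Hurder obtained further variable classes \cite{Hu81} and families of rigid classes \cite{Hu82}. Asuke \cite{As} found another rigid family, for the variant $WU_n$, and lists injectivity among the classical questions.

We settle the problem for the general holomorphic pseudogroup: \emph{the map $\Theta$ is injective in cohomology for every $n$}. Equivalently, the universal homomorphism
\[
H^\bullet(\Fa_n)\longrightarrow H^\bullet(B\overline\G_n^{\,\Cb};\Cb)
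\]
to the cohomology of the classifying space of framed holomorphic foliations is injective. The same holds relative to any reductive subgroup of $\GL_n(\Cb)$. For the real pseudogroup our result is partial, and concerns the equivariant Chern classes of \cite[\S4.3]{MR}.

\medskip

Section \ref{S1} sets up the complexes and reduces the problem to a statement about Chern forms. In Section \ref{S2} we construct a logarithmic foliation of codimension $n$ on a product of projective spaces. Its singularities have complex codimension $n+1$, so removing them does not change the cohomology in degrees $\le 2n$, which is exactly the range allowed by Bott's vanishing theorem \cite{Bo70}. After division by a cyclic symmetry, the truncated Chern ring becomes a retract of that cohomology (Proposition \ref{retract}). Logarithmic foliations are classical (see \cite{CL}), and linear actions in general position have long supplied examples \cite{BB,Me}. What is new here is their use to split the whole characteristic homomorphism.

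The splitting is the main result, Theorem \ref{main} in Section \ref{S3}. It also shows that every Gelfand-Fuks class of positive degree is detected on a sphere (Corollary \ref{spheres}).

Section \ref{S4} treats real foliations. The Pontryagin ring of the normal bundle vanishes in degrees $>2n$ by \cite{Bo70}, and injects in degrees $\le n+2$ by Thurston's connectivity theorem \cite{Th}. The gap between the two bounds is an old question (see \cite{NY}), on which the best result we know is \cite[\S2]{Hu24}. Theorem \ref{real} contains that result and gives injectivity in degrees $\le 8n/5$. It also shows that the component $\ch_{2k}$ of the Chern character is non-zero whenever $2k<n$.

\tableofcontents

\section{Hopf cyclic and equivariant cohomology}\label{S1}

We fix $n\ge1$. In Sections \ref{S1}--\ref{S3} forms and cochains have complex coefficients, and differential graded algebras (dgas) are graded commutative.

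\subsection{The Bott complex of the holomorphic pseudogroup}

Let $\Fa_n$ be the Lie algebra of formal vector fields on $\Cb^n$, and $C^\bullet(\Fa_n)$ the dga of its continuous $\Cb$-multilinear alternating cochains. This is the complexified Gelfand-Fuks complex of $\Rb^n$. For a closed subgroup $K$ of the unitary group $U_n$, we write $C^\bullet(\Fa_n,K)$ for the $K$-basic cochains. Every reductive algebraic subgroup of $\GL_n(\Cb)$ is conjugate to the complexification of such a $K$, so this covers all the reductive relative complexes.

Let $\G$ be the groupoid of germs of local biholomorphisms of $\Cb^n$, and $F$ the bundle of complex linear frames of $\Cb^n$. Let $J$ be the space of infinite jets $\kappa$ of holomorphic coordinate systems centered at a point $x\in\Cb^n$. Inversion identifies $J$ with the bundle of frames of infinite order. Hence each $\omega\in C^\bullet(\Fa_n)$ defines a $\G$-invariant holomorphic form $\tilde\omega$ of finite order on $J$, and $\omega\mapsto\tilde\omega$ is a map of dgas \cite{Bo76}.

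The projection $J\to F$, $\kappa\mapsto(d\kappa_x)^{-1}$, has affine fibers. The actions of $\G$ and of $\GL_n(\Cb)$ preserve this affine structure, so convex combinations of sections are natural. A locally invertible holomorphic map $\phi:V\to\Cb^n$, with $V\subset\Cb^n$ open, defines the $\GL_n(\Cb)$-equivariant section
\[
\sigma_\phi(u)=j^\infty_x\Big((\phi'(x)u)^{-1}\big(\phi-\phi(x)\big)\Big),\qquad u\in F_x,\ x\in V.
\]

A $(p,q)$-cochain $c$ of the \emph{Bott complex} $C^\bullet_\Bott(F/K)$ assigns to every $V$, and to any such maps $\phi_0,\dots,\phi_p$ on $V$, a smooth $q$-form on $(F|_V)/K$. It is subject to the condition
\[
c(\phi_0\phi,\dots,\phi_p\phi)=\phi^*c(\phi_0,\dots,\phi_p)
\]
for all locally invertible holomorphic $\phi:V'\to V$. The two differentials are the alternating sum of the face maps and the de Rham differential.

This is the de Rham complex of the nerve of $\G\ltimes F/K$. By analytic continuation, the nerve consists of Hausdorff manifolds with second countable components. The cohomology $H^\bullet_\G(F/K)$ is therefore that of the classifying space \cite{BSS}. This space is $B\overline\G_n^{\,\Cb}$ for $K=\{1\}$, and $B\G_n^{\Cb}$ for $K=U_n$. With the usual signs for integration along the fiber, the canonical chain map is
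\begin{equation}\label{D}
\begin{gathered}
\Dc:C^\bullet(\Fa_n,K)\to C^\bullet_\Bott(F/K),\\
\Dc(\omega)(\phi_0,\dots,\phi_p)=\int_{\Delta^p}\Big(\sum_it_i\sigma_{\phi_i}\Big)^*\tilde\omega .
\end{gathered}
\end{equation}

\subsection{The Hopf cyclic subcomplex}

Identify $F$ with the affine group $G$. For $\varphi\in G$, the composite $\phi\triangleleft\varphi:=\sigma_\phi(\varphi)\circ\varphi$ is a jet at $0$ tangent to the identity. Let $C^\bullet_\Hc\subset C^\bullet_\Bott(F)$ consist of the antisymmetric cochains of the form
\[
c(\phi_0,\dots,\phi_p)|_\varphi=\sum_IP_I(\phi_0\triangleleft\varphi,\dots,\phi_p\triangleleft\varphi)\,\alpha_I|_\varphi ,
\]
where the $P_I$ are polynomials in the jets and the $\alpha_I$ are left invariant holomorphic forms on $G$. Denote the inclusion by $\Theta$.

The covariance condition, the two differentials and the map \eqref{D} are all expressed by polynomial identities in finite jets. Since real jets are Zariski dense among complex jets, $C^\bullet_\Hc$ is the same complex as for the real pseudogroup. Evaluation at $\varphi=e$ identifies it with the complex $C_{\rm c\text{-}w}$ of \cite{MR}, whose cohomology, graded by parity, is $HP^\bullet(\Hc_n;\Cb_\delta)$. Up to a normalizing constant in each degree $p$, our $\Theta$ is given by the formula of \cite[\S3.2]{MR}. For the general pseudogroup, the main theorem of that paper reads as follows.

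\begin{theorem}[{\cite[\S\S2.2--2.3]{MR}}]\label{MR}
One has $\Dc=\Theta\circ\Ec$, where $\Ec:C^\bullet(\Fa_n)\to C^\bullet_\Hc$ is a quasi-isomorphism.
\end{theorem}

The same is true for the $O_n$-basic subcomplexes \cite[\S3.1]{Mos}.

\subsection{From equivariant cohomology to foliations}

Let $\Fc$ be a holomorphic foliation of codimension $n$ on a manifold $M$, defined by submersions $f_\alpha:M_\alpha\to\Cb^n$. Let $\nu$ be its normal bundle and $P$ the frame bundle of $\nu$. The transverse jets form a bundle over $P$ with affine fibers. It carries the forms $\tilde\omega$ and the local sections $\sigma_{f_\alpha}$. A partition of unity $\{\chi_\alpha\}$ gives the global equivariant section $\sigma=\sum\chi_\alpha\sigma_{f_\alpha}$, and thereby the characteristic homomorphism of dgas
\[
\lambda_K:C^\bullet(\Fa_n,K)\to\Om(P/K),\qquad\lambda_K(\omega)=\sigma^*\tilde\omega .
\]

There is also a chain map $f^*$ from $C^\bullet_\Bott(F/K)$ to the \v Cech-de Rham complex of $P/K$. Locally one writes $f_{\alpha_i}=\phi_if_{\alpha_0}$, and lets $(f^*c)_{\alpha_0\dots\alpha_p}$ be the pull-back of $c(\phi_0,\dots,\phi_p)$ by $f_{\alpha_0}$. In cohomology $f^*$ is the map induced by the classifying map of $\Fc$.

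\begin{lemma}\label{compare}
The maps $\lambda_K$ and $f^*\circ\Dc$ agree in cohomology.
\end{lemma}

\begin{proof}
Over $M_{\alpha_0}\cap\dots\cap M_{\alpha_p}$, pull back $\tilde\omega$ by the family of equivariant sections
\[
(1-\varepsilon)\sum_it_i\sigma_{f_{\alpha_i}}+\varepsilon\sigma,\qquad (t,\varepsilon)\in\Delta^p\times[0,1],
\]
and integrate over $\Delta^p\times[0,1]$. By Stokes' formula this is a chain homotopy between the integrals at the two ends. At $\varepsilon=0$ one obtains $f^*\Dc(\omega)$. At $\varepsilon=1$ the section does not depend on $t$, so only the component $p=0$ remains, and it equals $\lambda_K(\omega)$.
\end{proof}

Choose a Hermitian metric on $\nu$, and let $Q\subset P$ be the bundle of unitary frames. The inclusion $Q/K\to P/K$ is a homotopy equivalence. From now on we regard $\lambda_K$ as taking values in $\Om(Q/K)$, and write $\lambda=\lambda_{\{1\}}$.

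\subsection{Reduction to Chern forms}

The homomorphism $\lambda$ commutes with the action of $U_n$ and with the contractions by $\Fu_n$. The projection $\Fa_n\to\gl_n(\Cb)=\Fu_n\otimes\Cb$ is a connection in $C^\bullet(\Fa_n)$, and $\lambda$ sends it to a linear connection on $\nu$. Thus the Weil algebra $W$ of $\gl_n(\Cb)$ maps to both $C^\bullet(\Fa_n)$ and $\Om(Q)$, compatibly with $\lambda$.

Let $S=\Cb[s_1,\dots,s_n]\subset W$ be the ring of invariant polynomials. Here $s_k$ has degree $2k$ and is normalized to represent $k!\,\ch_k$. Put
\[
A=S/S^{>2n}.
\]
By the theorem of Gelfand and Fuks (\cite{GF}, \cite[\S2.2]{Fu86}), the Chern-Weil map $S\to C^\bullet(\Fa_n,U_n)$ vanishes on $S^{>2n}$ and induces a quasi-isomorphism
\begin{equation}\label{GF}
A\longrightarrow C^\bullet(\Fa_n,U_n).
\end{equation}
Composing it with $\lambda_{U_n}$ makes $\Om(M)$ an $A$-algebra.

Let $S_K$ be the ring of $K$-invariant polynomials on the Lie algebra $\Fk$ of $K$. For a dga $B$ with a homomorphism $S\to B$, set
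\[
\Kc(B)=B\otimes S_K\otimes\wedge(h_1,\dots,h_n),\qquad dh_k=s_k\otimes1-1\otimes s_k|_\Fk .
\]
The finite filtration by word length in the $h_k$ shows that the functor $\Kc$ preserves quasi-isomorphisms. The next statement is the standard model of H.~Cartan \cite{Ca}; see also \cite{GHV}.

\begin{lemma}\label{Cartan}
There are quasi-isomorphisms of dgas
\[
\Kc(A)\to C^\bullet(\Fa_n,K),\qquad\Kc(\Om(M))\to\Om(Q/K),
\]
which intertwine the homomorphism $\Kc(A)\to\Kc(\Om(M))$ with $\lambda_K$.
\end{lemma}

\begin{proof}
A $K$-invariant projection $\Fu_n\to\Fk$ gives a quasi-isomorphism from $S_K$ to the $K$-basic subalgebra $W_K$ of $W$, and restriction to $\Fk$ is a left inverse. Hence $s_k-s_k|_\Fk$ is exact in $W_K$. Choose primitives $h_k\in W_K$.

For $\mathcal A=C^\bullet(\Fa_n)$ or $\Om(Q)$, the map $W\to\mathcal A$ now defines a homomorphism $\Kc(\mathcal A_{U_n})\to\mathcal A_K$, where the subscripts denote basic elements. These two homomorphisms are compatible with $\lambda$. Filter the source by the degree in $\mathcal A_{U_n}$, and the target by the horizontal degree. Because $U_n$ is compact and connected, the map of $E_1$-terms is the identity of $\mathcal A_{U_n}$ tensored with
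\[
H^\bullet\big(S_K\otimes\wedge(h_1,\dots,h_n)\big)\longrightarrow H^\bullet(U_n/K).
\]
This is an isomorphism by Cartan's theorem on homogeneous spaces. (For disconnected $K$, take the invariants of the group of components on both sides.) It remains to use \eqref{GF}.
\end{proof}

\section{A universal logarithmic foliation}\label{S2}

\subsection{Construction}

Put
\[
b=n^2+1,\qquad r=b^{\,n+1},\qquad N=(n+1)r,\qquad\zeta=e^{2\pi i/N}.
\]
Label the coordinates of $\Cb^N$ as $w_a$, $a\in\Zb/N$. Divide them into $r$ blocks of size $n+1$ according to the class $j\in\Zb/r$ of $a$. The torus $T=(\Cb^*)^r$ acts by rescaling each block.

Let $U\subset\Cb^N$ be the set of points at which at most $n$ coordinates vanish. No block vanishes entirely at such a point. So $T$ acts freely on $U$, and
\[
Y_0=U/T\ \subset\ Y=(\Pb^n)^r
\]
is a Zariski open set whose complement has complex codimension $n+1$. Consider the space
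\[
\Fh=\Big\{\xi\in\Cb^N\ :\ \sum_a\zeta^{ak}\xi_a=0\ \text{ for }1\le k\le n\Big\}.
\]
It acts on $U$ by the commuting vector fields $\sum_a\xi_aw_a\,\partial/\partial w_a$.

\begin{lemma}\label{fol}
The orbits of $\Fh$ descend to a regular algebraic foliation $\Fc_0$ of codimension $n$ on $Y_0$. Its normal bundle $\nu_0$ fits in an exact sequence
\begin{equation}\label{euler}
0\to\Oc^{N-n}\to\bigoplus_{j\in\Zb/r}\Oc_j(1)^{\oplus(n+1)}\to\nu_0\to0,
\end{equation}
where $\Oc_j(1)$ is the hyperplane bundle of the $j$-th factor of $Y$.
\end{lemma}

\begin{proof}
If $I\subset\Zb/N$ has $m$ elements, $1\le m\le n$, the Vandermonde matrix $(\zeta^{ak})_{a\in I,\,1\le k\le m}$ is invertible. Hence $\dim\Fh=N-n$, and every non-zero $\xi\in\Fh$ has more than $n$ non-zero components. It follows that the vector field of $\xi$ vanishes nowhere on $U$. So the orbits form a regular $T$-invariant foliation of codimension $n$.

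The Lie algebra of $T$ is contained in $\Fh$, because
\[
\sum_{l=0}^n\zeta^{(j+lr)k}=\zeta^{jk}\sum_{l=0}^ne^{2\pi ilk/(n+1)}=0,\qquad1\le k\le n .
\]
The foliation therefore descends to $Y_0$. Its normal bundle on $U$ is the cokernel of the $T$-equivariant injection $U\times\Fh\to U\times\Cb^N$, where $T$ acts trivially on $\Fh$. Division by $T$ gives \eqref{euler}.
\end{proof}

Where all the coordinates are non-zero, $\Fc_0$ is defined by the $n$ closed logarithmic forms $\sum_a\zeta^{ak}\,dw_a/w_a$.

The shift $a\mapsto a+1$ preserves $U$ and $\Fh$, and it normalizes $T$. Thus $\Zb/N$ acts on $(Y_0,\Fc_0)$. It permutes the factors of $Y$ cyclically, by isometries of the Fubini-Study metrics. Let the same group act freely on $\Cb^{n+1}\setminus0$, through multiplication by $\zeta$, and define
\[
M=\big(Y_0\times(\Cb^{n+1}\setminus0)\big)\big/(\Zb/N).
\]
This is a connected smooth quasi-projective variety. The pull-back of $\Fc_0$ to the product descends to a regular algebraic foliation $\Fc$ of codimension $n$ on $M$. From here until the end of Section \ref{S3}, the symbols $\nu$, $P$, $Q$ and $\lambda_K$ refer to this foliation.

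\subsection{The Chern ring as a retract}

Let $R=\Cb[x_j:j\in\Zb/r]$ with $\deg x_j=2$, and let $R^{\rm cyc}$ be the subring invariant under the cyclic permutations of the variables. Put
\[
\bar R=R^{\rm cyc}/(R^{\rm cyc})^{>2n}.
\]
Substitute for $x_j$ the Fubini-Study form of the $j$-th factor, normalized to represent $c_1(\Oc_j(1))$. Invariant polynomials then give forms which descend to $M$. We obtain a homomorphism of dgas $\mu:R^{\rm cyc}\to\Om(M)$.

\begin{lemma}\label{coh}
The map $\mu$ induces an isomorphism in cohomology in degrees $\le2n$. The class $k!\,\ch_k(\nu)$, $1\le k\le n$, is represented by $\mu(\tau_k)$, where
\[
\tau_k=(n+1)\sum_jx_j^k .
\]
\end{lemma}

\begin{proof}
The ring $H^\bullet(Y)=R/(x_j^{n+1})$ agrees with $R$ in degrees $\le2n$. Since $Y\setminus Y_0$ has real codimension $2n+2$, the groups $H^k(Y,Y_0)$ vanish for $k\le2n+1$. So $H^k(Y)\cong H^k(Y_0)$ for $k\le2n$. The factor $\Cb^{n+1}\setminus0$ is $2n$-connected and does not contribute in this range. Finally, $H^\bullet(M)$ is the invariant part of the cohomology of the finite cover $Y_0\times(\Cb^{n+1}\setminus0)$. This proves the first claim. The second can be checked on that cover, where it follows from \eqref{euler}.
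\end{proof}

Let $\tau:A\to\bar R$ be the homomorphism with $\tau(s_k)=\tau_k$. The number $r$ was chosen for the sake of the following fact.

\begin{proposition}\label{retract}
There is a homomorphism of graded algebras $\rho:\bar R\to A$ such that $\rho\circ\tau=\mathrm{Id}$.
\end{proposition}

\begin{proof}
Introduce Fourier variables $y_m$, $m\in\Zb/r$, by $x_j=\sum_me^{2\pi ijm/r}y_m$. Then $R^{\rm cyc}$ is spanned by the monomials $y_{m_1}\cdots y_{m_k}$ with $m_1+\dots+m_k=0$ in $\Zb/r$. Moreover
\begin{equation}\label{fourier}
\tau_k=(n+1)\,r\sum_{m_1+\dots+m_k=0}y_{m_1}\cdots y_{m_k},
\end{equation}
where the sum is over ordered $k$-tuples.

We shall use the following property of integers $d_2,\dots,d_n$ with $|d_k|<b$:
\begin{equation}\label{digits}
\sum_{k=2}^nd_kb^k\equiv0\pmod r\quad\Longrightarrow\quad d_2=\dots=d_n=0 .
\end{equation}
Indeed, if $k$ were the least index with $d_k\ne0$, reduction modulo $b^{k+1}$ would show that $b$ divides $d_k$.

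By \eqref{digits}, the variables
\[
y_0,\qquad v_k=y_{b^k},\qquad v'_k=y_{-(k-1)b^k}\qquad(2\le k\le n)
\]
are distinct. Set all the other $y_m$ equal to zero. Consider a surviving monomial $y_0^\gamma\prod_kv_k^{\alpha_k}(v'_k)^{\beta_k}$ of polynomial degree $\le n$. It is invariant if and only if
\[
\sum_k\big(\alpha_k-(k-1)\beta_k\big)b^k\equiv0\pmod r .
\]
The coefficients in this sum have absolute value at most $n^2<b$. So, by \eqref{digits}, invariance means that $\alpha_k=(k-1)\beta_k$ for all $k$. In other words, the monomial is a product of the algebraically independent elements
\[
u_1=y_0,\qquad u_k=v_k^{k-1}v'_k\quad(2\le k\le n),\qquad\deg u_k=2k .
\]
Our substitution therefore defines a homomorphism of graded algebras
\[
\rho':\bar R\to A':=\Cb[u_1,\dots,u_n]/(\deg>2n).
\]
By \eqref{fourier}, $\rho'(\tau_k)$ is the sum of $(n+1)rk\,u_k$ and a polynomial in $u_1,\dots,u_{k-1}$. Hence $\rho'\tau:A\to A'$ is an isomorphism, and we may take $\rho=(\rho'\tau)^{-1}\rho'$.
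\end{proof}

\section{Splitting of the characteristic homomorphism}\label{S3}

\subsection{From cohomology to differential forms}

Secondary classes depend on the vanishing of the Chern polynomials of degree $>2n$ as differential forms. We must therefore lift Proposition \ref{retract} to the level of forms. By an \emph{$A$-dga} we mean a dga equipped with a homomorphism of dgas from $A$.

\begin{proposition}\label{zigzag}
There is a diagram of $A$-dgas and $A$-algebra homomorphisms
\[
\Om(M)\xleftarrow{\ \sim\ }\Om'\longrightarrow\bar\Om_1\xleftarrow{\ \sim\ }\bar\Om[t,dt]\longrightarrow\bar\Om_0\xleftarrow{\ \sim\ }\bar R\xrightarrow{\ \rho\ }A,
\]
in which the arrows pointing to the left are quasi-isomorphisms. The structure map of $\Om(M)$ is given by $\lambda$, and that of the last term is the identity.
\end{proposition}

\begin{proof}
Let $\Om'\subset\Om(M)$ consist of the constants in degree $0$, a linear complement of $d\Om^0(M)$ in degree $1$, and all forms in degrees $\ge2$. This is a sub-dga, and the inclusion is a quasi-isomorphism. It contains the images of $A$ and of $\mu$.

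Let $C$ be a linear complement of the closed forms in $\Om^{2n}(M)$. Since $\Om'$ has only constants in degree $0$, the subspace $C\oplus\Om^{>2n}(M)$ is a differential ideal of $\Om'$. Let $\bar\Om$ be the quotient. It vanishes in degrees $>2n$, and it has the same cohomology as $M$ in degrees $\le2n$. By Lemma \ref{coh}, $\mu$ induces a quasi-isomorphism $\bar\mu:\bar R\to\bar\Om$.

We make $\bar R$ an $A$-dga through $\tau$. Write $\bar\Om_1$ for $\bar\Om$ with the structure map induced by $\lambda$, and $\bar\Om_0$ for $\bar\Om$ with the structure map $\bar\mu\tau$. Again by Lemma \ref{coh}, there are $\beta_k\in\bar\Om^{2k-1}$ such that
\[
\lambda(s_k)=\bar\mu(\tau_k)+d\beta_k\quad\text{in }\bar\Om,\qquad1\le k\le n .
\]
Let $\bar\Om[t,dt]$ be the tensor product of $\bar\Om$ with the polynomial forms on a line. Define a homomorphism of dgas
\[
S\to\bar\Om[t,dt],\qquad s_k\mapsto\bar\mu(\tau_k)+d(t\beta_k).
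\]
The target vanishes in degrees $\ge2n+2$, whereas $S^{>2n}$ lies in degrees $\ge2n+2$. So this homomorphism factors through $A$, and makes $\bar\Om[t,dt]$ an $A$-dga.

Evaluation at $t=1$ and at $t=0$ gives quasi-isomorphisms of $A$-dgas from $\bar\Om[t,dt]$ to $\bar\Om_1$ and to $\bar\Om_0$. The map $\bar\mu:\bar R\to\bar\Om_0$ is one of $A$-dgas by definition, and so is $\rho$, by Proposition \ref{retract}.
\end{proof}

\subsection{The injectivity theorem}

Recall that the homotopy category of dgas is obtained by inverting the quasi-isomorphisms.

\begin{theorem}\label{main}
Let $n\ge1$, and let $K$ be any closed subgroup of $U_n$.
\begin{itemize}
\item[a)] The characteristic homomorphism $\lambda_K:C^\bullet(\Fa_n,K)\to\Om(Q/K)$ of the algebraic foliation $(M,\Fc)$ has a left inverse in the homotopy category of dgas.
\item[b)] The canonical map $\Dc:H^\bullet(\Fa_n,K)\to H^\bullet_\G(F/K)$ is injective.
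\item[c)] The inclusion $\Theta$ of the Hopf cyclic complex of $\Hc_n$ in the Bott complex of the holomorphic pseudogroup is injective in cohomology. The same holds relative to $O_n$.
\end{itemize}
\end{theorem}

\begin{proof}
Apply the functor $\Kc$ to the diagram of Proposition \ref{zigzag}. The result is a diagram of $\Kc(A)$-dgas, leading from $\Kc(\Om(M))$ to $\Kc(A)$, in which the backward arrows are quasi-isomorphisms. It defines a morphism $\Kc(\Om(M))\to\Kc(A)$ in the homotopy category. Since every arrow commutes with the structure maps, this morphism is a left inverse of $\Kc(A)\to\Kc(\Om(M))$. By Lemma \ref{Cartan}, this proves a).

In particular $\lambda_K$ is injective in cohomology, and b) follows from Lemma \ref{compare}. Part c) follows from b), together with Theorem \ref{MR} and its $O_n$-relative version.
\end{proof}

Take $K=\{1\}$. Then the entire Vey basis of $H^\bullet(\Fa_n)$ is linearly independent on the smooth quasi-projective variety $P$, with its canonically framed algebraic foliation.

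\begin{remark}
The groupoid $\G\ltimes F$ is \'etale and Hausdorff, and it preserves orientation. So $H^\bullet_\G(F)$ embeds in the periodic cyclic cohomology of its convolution algebra, as the summand supported on the units (\cite[III.2.$\delta$]{Co}, \cite{BN}). By Theorem \ref{main}, the transfer of $HP^\bullet(\Hc_n;\Cb_\delta)$ through the Bott complex to that cyclic cohomology is injective.
\end{remark}

The multiplicative nature of the splitting gives more than independence.

\begin{corollary}\label{spheres}
Every non-zero class $\alpha\in H^m(\Fa_n)$, $m>0$, is non-zero on some sphere $S^m\to B\overline\G_n^{\,\Cb}$.
\end{corollary}

\begin{proof}
The Vey cocycles in $\Kc(A)$, for $K=\{1\}$, represent a basis of $H^{>0}(\Fa_n)$, and all their products vanish \cite[\S2.2]{Fu86}. So $C^\bullet(\Fa_n)$ is quasi-isomorphic to its cohomology with the zero product in positive degrees. Hence $\alpha$ has non-zero image in the indecomposables of the minimal model. By Theorem \ref{main} a), the same is true of $\lambda(\alpha)$ in the minimal model of $Q$.

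Lemma \ref{coh} gives $H^1(M)=0$ and $c_1(\nu)\ne0$, so $H^1(Q)=0$. The $\Qb$-completion $Q_\Qb$ is therefore simply connected and has the same rational cohomology as $Q$ \cite[Ch.~VII]{BK}. This cohomology is of finite type. By rational homotopy theory \cite{FHT}, $\lambda(\alpha)$ is non-zero on $\pi_m(Q_\Qb)$.

The space $B\overline\G_n^{\,\Cb}$ is simply connected \cite{Ad}. The classifying map of $Q$ thus induces a map from $Q_\Qb$ to the rationalization of $B\overline\G_n^{\,\Cb}$. By Lemma \ref{compare} it pulls $\Dc(\alpha)$ back to $\lambda(\alpha)$. So $\Dc(\alpha)$ is non-zero on $\pi_m(B\overline\G_n^{\,\Cb})\otimes\Qb$.
\end{proof}

\section{Real case}\label{S4}

Let $B\G_n$ be the classifying space of smooth Haefliger structures of real codimension $n$. By Segal's theorem \cite{Se} it has the cohomology of the discrete group $\mathrm{Diff}(\Rb^n)$. This is the cohomology computed by the Bott complex of $\Rb^n$ in \cite[\S4.3]{MR}, where the Hopf cyclic Chern classes become the Chern classes of the complexified normal bundle.

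For a real vector bundle $\nu$, write $s_k(\nu)=k!\,\ch_k(\nu\otimes\Cb)$. These classes are additive under direct sums, and vanish for odd $k$. The even ones generate the real Pontryagin ring.

\subsection{A foliation of codimension $2k+1$}

\begin{lemma}\label{poincare}
For every $k\ge1$ there is a smooth foliation of real codimension $2k+1$ whose normal bundle $\nu$ satisfies $s_{2k}(\nu)\ne0$.
\end{lemma}

\begin{proof}
Put $j=2k-1$. Let $\Zb^j\times\Cb^*$ act on
\[
\Rb^j\times(\Rb/\Zb)^j\times(\Cb^2\setminus0)\times(\Cb^{2k+1}\setminus0)
\]
by
\[
(m,z)\cdot(u,y,w_1,w_2,v)=\big(u+m,\ y,\ z\,e^{2\pi i\langle m,y\rangle}w_1,\ z^2w_2,\ zv\big).
\]
The action is free and proper. The quotient $X$ is the complement of the zero section in the bundle
\[
E=(L\otimes\Oc(1))\oplus\Oc(2)\quad\text{over}\quad B=(\Rb/\Zb)^{2j}\times\Pb^{2k},
\]
where $L$ is the Poincar\'e line bundle of the torus. Put $x=c_1(L)=\pm\sum du_i\wedge dy_i$ and $t=c_1(\Oc(1))$. Then $x^j\ne0$ and $x^{j+1}=0$.

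Consider the foliation spanned by the $u$-directions, the $v$-directions and the complex flow of $w_1\partial_{w_1}+2w_2\partial_{w_2}$. It is regular, of real codimension $j+2=2k+1$. It is invariant under the group, and its leaves contain the $\Cb^*$-orbits. It therefore descends to $X$.

The forms $dy_i$ map its normal bundle $\nu$ onto a trivial bundle. The kernel is the quotient of the pull-back of $E$ by the nowhere vanishing section $(w_1,2w_2)$. This is a complex line bundle with Chern class $x+3t$. Hence
\[
s_{2k}(\nu)=2(x+3t)^{2k}.
\]

By the Gysin sequence, the kernel of $H^\bullet(B)\to H^\bullet(X)$ is the ideal generated by $c_2(E)=2t(x+t)$. The relation $t^{2k+1}=0$ plays no role in degree $4k$. We may thus compute in $H^\bullet((\Rb/\Zb)^{2j})[t]/(t^2+xt)$, which is free over the cohomology of the torus with basis $1,t$. There $t^l=(-x)^{l-1}t$ for $l\ge1$, and so
\[
(x+3t)^{2k}=x^{2k}+(1-4^k)\,x^{2k-1}t=(1-4^k)\,x^jt\ne0 .\qedhere
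\]
\end{proof}

\subsection{Independence of the equivariant Chern classes}

For a partition $\pi=(\pi_1,\dots,\pi_l)$ of $|\pi|$, put
\[
s_{2\pi}=s_{2\pi_1}\cdots s_{2\pi_l},\qquad w(\pi)=2|\pi|+\#\{i:\pi_i\ge2\}.
\]
The proof below combines Lemma \ref{poincare} with the product construction of Lawson and Hurder (see \cite[\S2]{Hu24}) and with Thom's triangularity argument for characteristic numbers.

\begin{theorem}\label{real}
The classes $s_{2\pi}$ with $w(\pi)\le n$ are linearly independent in $H^\bullet(B\G_n;\Rb)$. In particular:
\begin{itemize}
\item[a)] the component $\ch_{2k}$ of the equivariant Chern character is non-zero whenever $2k<n$;
\item[b)] the map $H^{4m}(BO_n;\Rb)\to H^{4m}(B\G_n;\Rb)$ is injective whenever $\lfloor5m/2\rfloor\le n$, and so in all degrees $\le8n/5$.
\end{itemize}
\end{theorem}

\begin{proof}
For $k\ge2$, Lemma \ref{poincare} provides a class $z_k\in H_{4k}(B\G_{2k+1};\Rb)$ with $\langle s_{2k},z_k\rangle\ne0$. For $k=1$ there is such a class already in $H_4(B\G_2;\Rb)$. Indeed, the homotopy fiber of $B\G_2\to BO_2$ is $3$-connected \cite{Th}, so the bundle $\Oc(1)$ over $\Pb^2$ is the normal bundle of a Haefliger structure.

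If $w(\pi)\le n$, take the product of the $z_{\pi_i}$ and add $n-w(\pi)$ trivial transverse directions. This gives a class $z_\pi\in H_{4|\pi|}(B\G_n;\Rb)$. By the additivity of the $s_{2k}$, the number $\langle s_{2\pi'},z_\pi\rangle$ vanishes unless $\pi'$ refines $\pi$. For $\pi'=\pi$ it is a positive integer multiple of $\prod_i\langle s_{2\pi_i},z_{\pi_i}\rangle$, and hence is not zero.

Suppose that $\sum a_{\pi'}s_{2\pi'}=0$ is a non-trivial relation among the classes in the statement. Choose $\pi$ with the largest number of parts among those with $a_\pi\ne0$. Evaluation on $z_\pi$ gives $a_\pi\langle s_{2\pi},z_\pi\rangle=0$, a contradiction.

Part a) is the case $\pi=(k)$. For b), a partition of $m$ has at most $\lfloor m/2\rfloor$ parts that are $\ge2$. So $w(\pi)\le\lfloor5m/2\rfloor\le n$ for all partitions $\pi$ of $m$, and the corresponding $s_{2\pi}$ form a basis of $H^{4m}(BO_n;\Rb)$.
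\end{proof}

The theorem of \cite[\S2]{Hu24} gives independence for the Pontryagin monomials with $\sum_i(4\pi_i-2)\le n$. This condition is preserved by refinement, so those monomials have the same span as the corresponding $s_{2\pi}$. Theorem \ref{real} lowers the codimension required by a part $k\ge2$ from $4k-2$ to $2k+1$. By Bott's vanishing theorem it cannot be lowered below $2k$.

\begin{remark}
We do not prove the real analogue of Theorem \ref{main}. Even for the Pontryagin ring, the degrees between $8n/5$ and $2n$ are only partly covered by Theorem \ref{real}. For the Chern character, the only component left undecided is $\ch_n$, for even $n\ge4$. On the holomorphic side, Theorem \ref{main} concerns the complex-linear classes, which are those of $\Hc_n$. It makes no claim about the mixed classes in $H^\bullet(WU_n)$ studied in \cite{As}, nor about the other primitive pseudogroups.
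\end{remark}

\end{document}
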